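# Max-Sum Dispersion in Fixed Dimension: Polynomial Solvability in the Plane and Strong NP-Hardness in Three Dimensions

Claude

*Autonomous unpublished manuscript*

## Results at a Glance

> **Part I: Exact planar optimization.** Under every norm on the plane, one linear program and a lossless rounding find $k$ of $n$ given points with maximum total pairwise distance.
>
> **Part II: Rectilinear intractability.** In three dimensions the problem is strongly NP-complete under $\ell_1$ and $\ell_\infty$.
>
> **Part III: Euclidean intractability.** The Euclidean problem is strongly NP-hard in three dimensions. So is Euclidean minimum bisection in the plane.
>
> **Part IV: Global synthesis.** For these three norms, dispersion is classified in every fixed dimension.

## Abstract

Max-sum dispersion, also called remote-clique or maximum diversity, asks for $k$ of $n$ points with the largest sum of pairwise distances. Its exact complexity has been open in every fixed dimension above one. We show that the planar problem is solvable in polynomial time under every norm. The algorithm is exact on a real RAM, and on a Turing machine when distances are rational. For Euclidean distances on a Turing machine, it attains additive error $\varepsilon$ in time polynomial in the input length and $\log(1/\varepsilon)$. From dimension three on, the problem is strongly NP-hard under $\ell_1$, $\ell_2$ and $\ell_\infty$, and has no FPTAS unless P = NP. Along the way we prove that Euclidean minimum bisection is strongly NP-hard in the plane. All proofs start by writing a sum of distances as a quadratic function of prefix counts.

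## 1. Purpose and reading paths

The paper contains one algorithm and two reductions. All three use identity (2.1).

- **Algorithmic path.** Read Section 2 and Part I.
- **Hardness path.** Read Sections 2 and 3, then Parts II and III. Part III uses only Lemma II.2 from Part II.

## 2. Problem, canonical formulation, and literature context

An instance of *max-sum dispersion* (MSD) consists of points $p_1,\dots,p_n$ in a normed space $\mathbb R^d$ and an integer $2\le k\le n$. Points may repeat. The task is to maximize
$$D(S)=\sum_{\{i,j\}\subseteq S}\|p_i-p_j\|\qquad\text{subject to } |S|=k.$$
*Scored MSD* adds $\sum_{i\in S}h_i$ to the objective, for given real scores $h_i$. *Minimum bisection* minimizes $\operatorname{cut}(S)=\sum_{i\in S,\,j\notin S}\|p_i-p_j\|$ subject to $|S|=n/2$.

The distance between two real numbers is the measure of the thresholds that separate them. Hence, for positions $t_i$ and real masses $\nu_i$,
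$$\sum_{i<j}\nu_i\nu_j|t_i-t_j|=\int_{\mathbb R}\Big(\sum_{t_i\le t}\nu_i\Big)\Big(\sum_{t_i>t}\nu_i\Big)\,dt.\tag{2.1}$$
When $\nu$ indicates a $k$-set, the integrand is $N(k-N)$, where $N$ is a prefix count.

### 2.1 Exact complexity and approximation

Ravi, Rosenkrantz and Tayi [15] solved MSD on the line and obtained asymptotic ratio $2/\pi$ in the Euclidean plane. Fekete and Meijer [8] gave a PTAS for $\ell_1$ in fixed dimension. They posed NP-hardness in fixed dimension as an open problem, and suggested that the rectilinear plane might be tractable.

Cevallos, Eisenbrand and Zenklusen [5] gave a PTAS for distances of negative type, based on a concave quadratic relaxation, and proved NP-hardness for that class. Cevallos, Eisenbrand and Morell [4] gave a PTAS for doubling metrics. They also proved NP-hardness for *squared* Euclidean distances in $\mathbb R^3$, leaving ordinary distances open. Dupin [6] records the planar problem as unresolved.

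Karpinski, Lingas and Sledneu [12] solved minimum bisection on lines and trees. They asked for the complexity of geometric partition problems above dimension one.

### 2.2 Prefix methodology and provenance

The starting idea comes from the work of Hall, Kellerer and Song on earliness–tardiness scheduling [11]. They integrate a minimum kernel over gaps to obtain squared prefix counts, and (2.1) is the same representation for distances. Parts II and III also adapt their two-state blocks, their compression of signed clusters into moments, their field correction, and their use of an anchor to supply a linear term.

Several other ingredients are classical:

- Planar norms are sums or integrals of projections; see Bolker [3].
- Formula (6.1) is the standard expression for a sum of largest values; see Ogryczak and Tamir [14].
- The rounding in Section 7 is Madow's systematic sampling [13]. Circular interval structure is exploited similarly by Bartholdi, Orlin and Ratliff [2].
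- Hardness through spin systems goes back to Barahona [1]. Emmerich [7] recently used an Ising reduction for planar Riesz-energy subset selection, whose kernel decreases with distance.

## 3. Contribution map and scope

| Problem | Closest established result | Result here |
|---|---|---|
| Planar MSD | PTAS [4, 5, 8] | Polynomial time for every norm |
| MSD in $\mathbb R^3$ | NP-hard for squared distances [4] | Strongly NP-hard for $\ell_1,\ell_2,\ell_\infty$ |
| Euclidean minimum bisection | Polynomial on the line [12] | Strongly NP-hard in the plane |

**Hardness convention.** Call a problem *gap-hard* if an NP-complete problem reduces to it with two properties:

1. The number of points, the coordinates and any scores are polynomially bounded.
2. The optima of yes- and no-instances lie on opposite sides of a threshold, at least an inverse polynomial away from it.

The data and threshold may be real numbers, provided they can be computed to any inverse-polynomial accuracy in polynomial time.

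Moving each point by at most $\delta$ changes every objective value by at most $n^2\delta$. We can therefore round to distinct points of a polynomially fine grid and rescale. So a gap-hard problem is strongly NP-hard on distinct integer points. It also has no FPTAS unless P = NP, since its values are polynomially bounded.

# Part I: Exact Planar Optimization

> **Part synopsis.** We write the objective as a sum over halfplanes and interpolate each term between integers. Moving fractional mass outward never lowers this relaxation, so the fractional points can be put in convex position. One cyclic threshold then rounds all halfplane counts at once.
>
> **Proof contract.** Neither the outward moves nor the rounding may lose any objective value.

## 4. Main theorem

**Theorem I.1.** Fix any norm on $\mathbb R^2$.

(a) Given the coordinates and pairwise distances, MSD is solvable exactly in $n^{O(1)}$ operations on a real RAM.

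(b) If these data are rational, MSD is solvable exactly in polynomial time on a Turing machine. This covers rational points under $\ell_1$ and $\ell_\infty$.

(c) For rational points under $\ell_2$ and $0<\varepsilon<1$, a Turing machine finds a $k$-set of value at least $\mathrm{OPT}-\varepsilon$ in time polynomial in the input length and $\log(1/\varepsilon)$.

Besides polynomial-time rational linear programming, we use one result of Vavasis and Ye [16]. A linear program with an integer constraint matrix, and real objective and right-hand side, can be solved exactly in a number of real-arithmetic operations polynomial in the encoding length of the matrix.

## 5. The canonical halfplane objective

**Lemma I.2 (Projection form).** One can compute $m\le\binom n2$ vectors $u_1,\dots,u_m$ such that
$$\|p_i-p_j\|=\sum_{r=1}^m|\langle u_r,p_i-p_j\rangle|\qquad\text{for all }i,j.$$

*Proof.* If all points coincide, take $m=0$. If they are collinear and $z$ is a nonzero difference, take $u_1=\|z\|z/\langle z,z\rangle$.

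Otherwise choose one nonzero difference $p_i-p_j$ from each parallel class. List these vectors and their negatives counterclockwise as $z_1,\dots,z_{2m}$, with indices modulo $2m$. Then $z_{r+m}=-z_r$, and consecutive vectors are independent. Define $a_r$ and $u_r$ by
$$\langle a_r,z_r\rangle=\|z_r\|,\qquad \langle a_r,z_{r+1}\rangle=\|z_{r+1}\|,\qquad u_r=\tfrac12(a_r-a_{r-1}).$$
Thus $a_{r+m}=-a_r$, $u_{r+m}=-u_r$ and $\langle u_r,z_r\rangle=0$.

The points $z_r/\|z_r\|$ lie in cyclic order on the boundary of the unit ball. They bound a convex polygon whose edges lie on the lines $\langle a_r,\cdot\rangle=1$. Hence $\langle a_{r-1},z_{r+1}\rangle\le\|z_{r+1}\|$, which says $\langle u_r,z_{r+1}\rangle\ge0$. It follows that $\langle u_r,z_s\rangle\ge0$ for $r\le s\le r+m$. Therefore
$$\|z_s\|=\tfrac12\langle a_s-a_{s-m},z_s\rangle=\sum_{r=s-m+1}^{s}\langle u_r,z_s\rangle=\sum_{r=1}^m|\langle u_r,z_s\rangle|.$$
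Every difference is a multiple of some $z_s$. ∎

Put $X=\{x\in[0,1]^n:\sum_i x_i=k\}$ and write $x(H)=\sum_{i\in H}x_i$. Define
$$\varphi(y)=2\sum_{a=1}^{k-1}\min\{y,a\}-(k-1)y\qquad(0\le y\le k).\tag{5.1}$$
This concave function vanishes at $0$ and has slope $k-2a-1$ on $[a,a+1]$. So it is the piecewise-linear interpolation of $y(k-y)$ at the integers.

**Definition I.3 (Halfplane relaxation).** With $H_{r,t}=\{i:\langle u_r,p_i\rangle>t\}$, let
$$G(x)=\sum_{r=1}^m\int_{\mathbb R}\varphi\big(x(H_{r,t})\big)\,dt\qquad(x\in X).$$

By (2.1) and Lemma I.2, $G(\mathbf 1_S)=D(S)$ for every $k$-set $S$.

Since $\varphi(0)=\varphi(k)=0$, only gaps between consecutive projections contribute. Thus
$$G(x)=\sum_H\Delta_H\,\varphi(x(H)),$$
where $H$ ranges over at most $m(n-1)$ halfplane sets and $\Delta_H>0$ is the corresponding gap length. Maximizing $G$ is the linear program
$$\max\sum_H\Delta_Hw_H,\qquad x\in X,\qquad 0\le w_H\le(k-2a-1)\,x(H)+a(a+1)\quad(a=0,\dots,k-1).\tag{5.2}$$

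> **Intuition.** Take a unit equilateral triangle, $k=2$, and all $x_i=2/3$. The quadratic extension $\sum_{i<j}x_ix_j\|p_i-p_j\|$ has value $4/3$. Interpolating each halfplane term gives $G(x)=1$, the true optimum.

## 6. Spreading fractional mass

**Lemma I.4 (Outward spreading).** Suppose $p_i=\sum_{j\ne i}\lambda_jp_j$ is a convex combination. Let $x\in X$ and $\delta\ge0$. Obtain $x'$ by subtracting $\delta$ from $x_i$ and adding $\delta\lambda_j$ to each other $x_j$. If $x'\in X$, then $G(x')\ge G(x)$.

*Proof.* By Jensen's inequality, $\sum_jx'_jf(p_j)\ge\sum_jx_jf(p_j)$ for every convex $f$, with equality when $f$ is affine.

Fix $r$, and put
$$t_j=\langle u_r,p_j\rangle-\min_l\langle u_r,p_l\rangle,\qquad y(t)=\sum_{t_j>t}x_j.$$
Direction $r$ contributes $\int_0^\infty\varphi(y(t))\,dt$ to $G(x)$. We treat the terms of (5.1) separately.

The linear term is a multiple of $\int_0^\infty y(t)\,dt=\sum_jx_jt_j$. This is unchanged, because $t_j$ is an affine function of $p_j$.

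For the other terms we have
$$\int_0^\infty\min\{y(t),a\}\,dt=\min_{\tau\ge0}\Big(a\tau+\sum_jx_j(t_j-\tau)^+\Big).\tag{6.1}$$
Indeed, the expression in parentheses equals $\int_0^\tau a\,dt+\int_\tau^\infty y(t)\,dt$, which is at least the left side. Since $y$ is nonincreasing, equality holds at $\tau=\inf\{t\ge0:y(t)\le a\}$.

For each fixed $\tau$, the quantity $(t_j-\tau)^+$ is a convex function of $p_j$. So every expression under the minimum weakly increases when $x$ becomes $x'$, and the minimum does too. Sum over $a$ and $r$. ∎

Call point $i$ *fractional* if $0<x_i<1$.

**Lemma I.5 (Convex position).** From any $x\in X$, at most $n$ spreading steps give $x'\in X$ with $G(x')\ge G(x)$ in which no fractional point lies in the convex hull of the other fractional points.

*Proof.* Suppose a fractional point lies in that hull. By Carathéodory's theorem it is a convex combination of at most three other fractional points, which can be found by enumeration. Apply Lemma I.4 with the largest feasible $\delta$. At least one fractional coordinate becomes integral, and no integral coordinate changes. ∎

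## 7. Cyclic threshold rounding

**Lemma I.6 (Lossless rounding).** If $x$ satisfies the convex-position condition of Lemma I.5, one can compute a $k$-set $S$ with $D(S)\ge G(x)$.

*Proof.* If $x$ is integral, there is nothing to prove. Otherwise the fractional points are the distinct vertices of a convex polygon or segment. Number them $1,\dots,f$ in cyclic order. Put $y_0=0$ and $y_j=x_1+\dots+x_j$. The total $y_f$ is an integer.

Choose $\theta$ uniformly from $[0,1)$. Let $S_\theta$ consist of all points with $x_i=1$ and all fractional points $j$ with
$$\lfloor y_j+\theta\rfloor-\lfloor y_{j-1}+\theta\rfloor=1.$$
This difference is always $0$ or $1$. So the number of selected points among $a+1,\dots,b$ is $\lfloor y_b+\theta\rfloor-\lfloor y_a+\theta\rfloor$. That number is the floor or ceiling of $y_b-y_a$, and its mean is $y_b-y_a$. In particular, $|S_\theta|=k$. Since the total is fixed, the complement of an index interval also receives the floor or ceiling of its mass, with the correct mean.

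A halfplane meets the vertices of a convex polygon in an index interval or the complement of one. Hence every halfplane set $H$ satisfies
$$|S_\theta\cap H|\in\{\lfloor x(H)\rfloor,\lceil x(H)\rceil\},\qquad \mathbb E\,|S_\theta\cap H|=x(H).$$
The function $\varphi$ is affine between these two integers, so $\mathbb E\,\varphi(|S_\theta\cap H|)=\varphi(x(H))$. Summing gives $\mathbb E\,D(S_\theta)=G(x)$.

The set $S_\theta$ changes only when some $y_j+\theta$ is an integer. There are therefore at most $n$ candidates, and we return the best. ∎

## 8. Algorithm and finite precision

> **Algorithm.**
> 1. Compute the vectors of Lemma I.2.
> 2. Solve the linear program (5.2).
> 3. Spread the solution as in Lemma I.5.
> 4. Return the best cyclic rounding from Lemma I.6.

*Proof of Theorem I.1.* The output satisfies $D(S)\ge\max_XG\ge\mathrm{OPT}$, so it is optimal.

**Real arithmetic.** The matrix of (5.2) has polynomial size and integer entries of magnitude at most $n$, so [16] applies. The other steps use polynomially many operations. Their floors involve only numbers in $[0,n+1]$ and can be found by comparisons. This proves (a).

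**Rational data.** The vectors $u_r$ and an optimal solution of (5.2) have polynomial bit length. Each spreading direction can be scaled to an integer vector of polynomial bit length that depends only on the input coordinates. One step multiplies a common denominator of $x$ by at most one entry of that vector. There are at most $n$ steps, which proves (b).

**Euclidean distances.** Each coordinate of $u_r$ is a linear combination of at most three distances, with rational coefficients of polynomial bit length. Within the stated time we can thus compute rational vectors $u'_r$ for which every $\sum_r|\langle u'_r,p_i-p_j\rangle|$ is within $\varepsilon/n^2$ of the true distance. Steps 2–4 are valid for arbitrary vectors, so they optimize this perturbed objective exactly. Each $k$-set changes value by at most $\varepsilon/2$, which proves (c). ∎

**Remark I.7.** The same proof allows scores $h_i=h(p_i)$ for any convex function $h$. Spreading does not decrease $\sum_ih_ix_i$, and rounding preserves its mean. Part III shows that arbitrary scores make the Euclidean planar problem hard.

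# Part II: Rectilinear Intractability

> **Part synopsis.** Three distant anchors turn small displacements out of a plane into arbitrary scores. Suitable scores complete the squares in three families of prefix counts, and the resulting penalty encodes numerical matching.
>
> **Notation reset.** Here $\mathbf 1=(1,1,1)$ and $\Pi=\{z\in\mathbb R^3:\langle\mathbf 1,z\rangle=0\}$.

## 9. Main theorem and the anchor lift

**Theorem II.1.** For every fixed $d\ge3$, MSD in $\mathbb R^d$ is gap-hard under $\ell_1$ and under $\ell_\infty$. Both decision problems are strongly NP-complete.

**Lemma II.2 (Anchor lift).** Let the norm be $\ell_1$, $\ell_2$ or $\ell_\infty$. If scored MSD on $\Pi$ is gap-hard, then so is MSD in $\mathbb R^3$.

*Proof.* Take points $z_1,\dots,z_n\in\Pi$, scores $h_i$ and cardinality $k$. Let the integer $\rho\ge1$ bound all $\|z_i\|$ and $|h_i|$. For a rational tolerance $0<\eta\le1$, set
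$$W=\lceil25n^2\rho/\eta\rceil,\qquad L=\lceil24nW\rho^2/\eta\rceil.$$

**Step 1: the anchor field.** Let $a_1,a_2,a_3$ be the coordinate permutations of the vector in the table, and put $A(p)=\sum_{r=1}^3\|p-La_r\|$.

| Norm | $a_1$ | $A(0)/L$ | $A(La_r)/L$ | $\gamma$ |
|---|---|---|---|---|
| $\ell_1$ | $(3,-1,-1)$ | $15$ | $16$ | $1$ |
| $\ell_2$ | $(3,-1,-1)$ | $3\sqrt{11}$ | $8\sqrt2$ | $-1/\sqrt{11}$ |
| $\ell_\infty$ | $(3,-2,-2)$ | $9$ | $10$ | $-1$ |

In each case $A(La_r)\ge A(0)+L$ and $\nabla A(0)=\gamma\mathbf 1$. For $\|p\|\le L/2$,
$$|A(p)-A(0)-\gamma\langle\mathbf 1,p\rangle|\le3\|p\|^2/L.\tag{9.1}$$
For $\ell_1$ and $\ell_\infty$ the left side is zero. For $\ell_2$, each of the three distances has Hessian norm at most $1/L$ in this ball.

**Step 2: the instance.** Take $W$ copies of each anchor $La_r$, together with the lifted points
$$p_i=z_i+\frac{h_i}{3\gamma W}\,\mathbf 1.$$
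The required cardinality is $3W+k$. Note that $\|p_i-z_i\|\le2\rho/W$ and $\|p_i\|\le2\rho\le L/6$.

**Step 3: every optimum contains all anchors.** Suppose a feasible set $S$ omits a copy of $La_r$. Then it contains a lifted point $p$. Exchanging the two changes the value by
$$\sum_{q\in S\setminus\{p\}}\big(\|La_r-q\|-\|p-q\|\big).$$
The same sum over all $3W$ anchor copies is $W(A(La_r)-A(p))$. This is at least $WL/2$, since $A(p)\le A(0)+3\|p\|$. The two index sets differ in at most $2n$ elements, and each term has magnitude at most $\|La_r-p\|\le6L$. The exchange therefore gains at least $WL/2-12nL>0$.

**Step 4: the remaining objective.** By (9.1), $WA(p_i)$ is within $\eta/(2n)$ of $WA(0)+h_i$. Lifting changes the total distance within any subset of the $z_i$ by at most $2n^2\rho/W\le\eta/2$. Hence the new optimum is within $\eta$ of the scored optimum plus the constant $D(\text{anchors})+kWA(0)$.

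An inverse-polynomial $\eta$ preserves the gap and keeps $W$ and $L$ polynomial. ∎

## 10. Reduction from numerical matching

Numerical 3-Dimensional Matching is strongly NP-complete [9, problem SP16]. After subtracting the target from one list, it reads as follows. We are given three lists of $k\ge2$ integers in $[-M,M]$, with $M$ polynomially bounded. Can the entries be partitioned into $k$ zero-sum triples, each using one entry from every list?

### 10.1 Constructed instance

For every zero-sum choice of one entry from each list, create the point of $\Pi$ with those three coordinates. If there are fewer than $k$ points, the answer is no.

For $c\in\{1,2,3\}$ and each integer $t\in[-M,M]$, let $T_{ct}$ count the entries of list $c$ that are at most $t$. Let $N_{ct}(S)$ count the selected points whose $c$th coordinate is at most $t$. Give a point $z$ the score
$$h(z)=\sum_{c,t:\ z_c\le t}(2T_{ct}-k).$$
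Under $\ell_1$, identity (2.1) gives $D(S)=\sum_{c,t}N_{ct}(k-N_{ct})$ for every $k$-set $S$. Therefore
$$D(S)+\sum_{z\in S}h(z)=\sum_{c,t}T_{ct}^2-\sum_{c,t}\big(N_{ct}(S)-T_{ct}\big)^2.\tag{10.1}$$

### 10.2 The "if" proof

The $k$ triples of a matching satisfy $N_{ct}=T_{ct}$ for all $c,t$. Their value is $\sum T_{ct}^2$.

### 10.3 The "only if" proof

Suppose a $k$-set has value above $\sum T_{ct}^2-1$. Then all the integer errors in (10.1) vanish. Taking differences in $t$ shows that the selected $c$th coordinates equal list $c$ as a multiset. For each $c$, assign the entries of list $c$ bijectively to selected points with that coordinate. This is a matching.

*Proof of Theorem II.1.* Scored MSD on $\Pi$ is thus gap-hard under $\ell_1$. On $\Pi$ one has $\|z\|_\infty=\|z\|_1/2$, so halving the scores handles $\ell_\infty$. Apply Lemma II.2, and append zero coordinates when $d>3$. Membership in NP holds because the distances are rational. ∎

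# Part III: Euclidean Intractability

> **Part synopsis.** A minimum bisection splits each tiny square alternately, so each square carries one spin. Rows of squares represent vertices, and columns of smaller squares represent edges. Symmetry cancels their interaction at crossings, except at two marked contacts per column.
>
> **Proof contract.** Every optimum must first lock each square and then each row and column. The remaining objective must count cut edges, with an error much smaller than the value of one edge.
>
> **Notation reset.** Here $|\cdot|$ is the Euclidean norm. All constants hidden by $O(\cdot)$ are absolute.

## 11. Main theorem and signed energy

**Theorem III.1.** The following Euclidean problems are gap-hard:

(a) minimum bisection in the plane;

(b) scored MSD in the plane;

(c) MSD in $\mathbb R^d$, for every fixed $d\ge3$.

For masses $\nu_i$ on a planar point set $P$, put
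$$E(\nu)=-\sum_{i<j}\nu_i\nu_j|p_i-p_j|.$$
Encode a bisection by signs $\nu_i=\pm1$ of total zero. Its cut value is $\tfrac12(D(P)+E(\nu))$.

A uniformly random unit vector $u$ satisfies $|z|=\frac\pi2\,\mathbb E|\langle u,z\rangle|$. So (2.1) gives, whenever $\sum_i\nu_i=0$,
$$E(\nu)=\frac\pi2\,\mathbb E\int_{\mathbb R}\Big(\sum_{\langle u,p_i\rangle\le t}\nu_i\Big)^2dt.\tag{11.1}$$

## 12. Constructed instance

We reduce from unweighted Max-Cut, which is NP-complete [10]. Number the vertices $1,\dots,n$ and the edges $1,\dots,m$, and put $s=n+m+1$. By adding isolated vertices, assume that $s$ exceeds a sufficiently large absolute constant.

**Numerical scales.** Set
$$\alpha=s^{-2},\qquad\beta=s^{-3},\qquad R=2s^9,\qquad\varepsilon=s^{-45}.$$

**Sites and weights.** Each site $z$ has a weight $\omega_z$, which will set the size of its square.

- Vertex $v$ has a *row* of sites $(i,vR)$, for $i=0,\dots,sR$, each of weight $1$.
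- Edge $e$ has a *column* of sites $(eR,j+\frac12)$, for $j=0,\dots,sR-1$, each of weight $\alpha$.
- If $e$ has endpoints $u<v$, change the weight of $(eR-1,uR)$ to $1+\beta$ and that of $(eR-1,vR)$ to $1-\beta$. These two sites are the *contacts* of $e$.

There are $N=O(s^{11})$ sites, at mutual distance at least $1/2$.

**Cells.** The point set $P$ contains four points for each site $z$.

- At a row site they are $z+\varepsilon\sqrt{\omega_z/2}\,(a,b)$ for $a,b=\pm1$, with reference sign $ab$.
- At a column site they are $z\pm\varepsilon\sqrt{\omega_z}\,(1,0)$ with reference sign $+$, and $z\pm\varepsilon\sqrt{\omega_z}\,(0,1)$ with reference sign $-$.

Each cell is a square of side $\ell_z=\varepsilon\sqrt{2\omega_z}$, and its reference signs alternate. A signing is *coded* if every cell carries its reference signs multiplied by a spin $\tau_z=\pm1$. Every coded signing is a bisection.

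**Effective interactions.** The reference-signed sum over a cell annihilates affine functions. On quadratics it acts as $\varepsilon^2\omega_z\mathcal D_z$, where $\mathcal D_z=2\partial_x\partial_y$ for a row site and $\mathcal D_z=\partial_x^2-\partial_y^2$ for a column site.

Expand $|p-q|$ through total degree four around two distinct sites $(z,z')$. All derivatives of orders one to five are $O(1)$ there. In the signed sum over both cells, only terms of degree two in each variable survive. The two coded cells therefore contribute
$$\varepsilon^4\omega_z\omega_{z'}\tau_z\tau_{z'}K(z-z')+O(\varepsilon^5)\tag{12.1}$$
to $E$, where $K=-\mathcal D_z\mathcal D_{z'}|\cdot|$. With $r=\sqrt{x^2+y^2}$, differentiation gives the row–row, column–column and row–column kernels
$$K_{\rm rr}=-\frac8{r^3}+\frac{60x^2y^2}{r^7},\qquad K_{\rm cc}=\frac7{r^3}-\frac{60x^2y^2}{r^7},\qquad K_{\rm rc}=\frac{30xy(x^2-y^2)}{r^7}.$$
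All three are $O(r^{-3})$, and $K_{\rm rc}$ is odd in each coordinate. Define the *spin energy*
$$H(\tau)=\sum_{\{z,z'\}}\omega_z\omega_{z'}\tau_z\tau_{z'}K(z-z').$$

## 13. Two locks and the master decomposition

**Lemma III.2 (Cell lock).** Every minimum bisection is coded. With $E_0=(4-2\sqrt2)\sum_z\ell_z$, every coded signing satisfies
$$E=E_0+\varepsilon^4\big(H(\tau)+O(s^{-23})\big).$$

*Proof.* **Step 1: every cell is balanced.** For a bisection, let $q_z$ be the sum of the signs in cell $z$. Collapsing all cells to their centres shows that its energy is $E(q)+O(N^2\varepsilon)$.

Suppose $q\ne0$, and project in a uniformly random direction. Two given sites land within $1/(2N^2)$ of each other with probability at most $\frac2\pi\arcsin(N^{-2})\le N^{-2}$. So with probability at least $1/2$, all projected gaps are at least $1/(2N^2)$.

In such a direction, consider the first site with $q_z\ne0$. It is not the last site, because $\sum_zq_z=0$. The gap after it has a nonzero integer prefix sum. By (11.1), $E(q)\ge\pi/(8N^2)$.

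Coded signings have energy $O(N^2\varepsilon)$, and $N^4\varepsilon=O(1/s)$. Hence every optimum has $q=0$.

**Step 2: every cell alternates.** Any two balanced cells interact by $O(\varepsilon^2)$, because Taylor terms of degree zero in either variable cancel. The internal energy of a balanced square is $(4-2\sqrt2)\ell_z$ if its signs alternate, and $2\sqrt2\,\ell_z$ otherwise.

Making a nonalternating cell alternate thus saves at least $\ell_z\ge\varepsilon/s$ internally. It costs only $O(N\varepsilon^2)$ externally. So every optimum is coded.

The energy formula follows by summing (12.1), since $N^2\varepsilon=O(s^{-23})$. ∎

Write $\tau_{e,j}$ for the spin at $(eR,j+\frac12)$. Call $\tau$ *locked* if each row $v$ has a constant spin $\sigma_v$ and each column $e$ has spins $\tau_{e,j}=(-1)^j\rho_e$ for some sign $\rho_e$.

**Lemma III.3 (Line lock).** Every minimizer of $H$ is locked. There are an absolute constant $\kappa>7$ and a number $H_0$, independent of the spins, such that every locked state satisfies
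$$H=H_0+\kappa s^{-5}\sum_{e=\{u<v\}}\rho_e(\sigma_u-\sigma_v)+O(s^{-6}).$$

*Proof.* Comparison with integrals gives two estimates.

(i) A site at distance at least $R-1$ from the line of a row or column has total absolute interaction $O(R^{-2})$ with that row or column.

(ii) The sum of $r^{-3}$ over $(x,y)\in\mathbb Z\times(\mathbb Z+\frac12)$ is $O(1)$. The part with $|x|>R$ is $O(1/R)$.

By (i), interactions between distinct parallel lines total $O(s^3/R)=O(s^{-6})$ in every state. The differences between the sites of one row and one column are distinct elements of $\mathbb Z\times(\mathbb Z+\frac12)$. By (ii), their interaction is $O(\alpha)$ in every state.

**Step 1: rows are constant.** Within a row the kernel is $-8/r^3<0$. A nonconstant row has an adjacent pair of opposite spins. Making the row constant therefore saves at least $16(1-\beta)^2\ge4$ internally. All other terms change by $O(m\alpha+s^{-6})=O(1/s)$. Hence a minimizer has constant rows. For the rest of the proof, consider only such states.

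**Step 2: crossings cancel.** Write each row weight as $1$ plus its contact perturbation, and consider first the unit weights. Fix a row and a column site. The row sites with horizontal offsets $x$ and $-x$ both exist for $|x|\le R$. Their contributions cancel, because $K_{\rm rc}$ is odd in $x$. By (ii), the uncancelled terms total $O(s^2/R)$ over all rows and columns.

By (i), the perturbations acting on columns of other edges total $O(s^2/R^2)$. Therefore
$$H=H_{\rm rows}+\sum_e(C_e+Z_e)+O(s^{-6}).\tag{13.1}$$
Here $H_{\rm rows}$ is the internal energy of the constant rows, which does not depend on $\sigma$. For $e=\{u<v\}$, the internal column energy and the contact term are
$$C_e=7\alpha^2\sum_{j<j'}\frac{\tau_{e,j}\tau_{e,j'}}{(j'-j)^3},$$
$$Z_e=\alpha\beta\sum_j\tau_{e,j}\Big[\sigma_uK_{\rm rc}\big(1,j+\tfrac12-uR\big)-\sigma_vK_{\rm rc}\big(1,j+\tfrac12-vR\big)\Big].$$
In particular, $Z_e=O(\alpha\beta)=O(s^{-5})$.

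**Step 3: columns alternate.** Fix $e$ and put $\xi_j=(-1)^j\tau_{e,j}$. Let $b_l$ count the pairs at distance $l$ on which $\xi$ differs. Each such pair spans an adjacent sign change, so $b_l\le l\,b_1$. Thus $C_e$ exceeds its value at constant $\xi$ by
$$14\alpha^2\sum_{l\ge1}\frac{(-1)^{l+1}b_l}{l^3}\ \ge\ 14\alpha^2b_1\Big(1-\sum_{l\text{ even}}\frac1{l^2}\Big)\ \ge\ 7s^{-4}b_1.$$
The last step uses $\pi^2/24<1/2$. Making $\xi$ constant changes the other terms of (13.1) by only $O(s^{-5})$. Hence a minimizer has $b_1=0$ in every column, and is locked.

**Step 4: the contact strength.** In a locked state, let $H_0=H_{\rm rows}+\sum_eC_e$. This does not depend on $\sigma$ or $\rho$. Extend the sum in $Z_e$ to all integers $j$. Since $R$ is even,
$$Z_e=\kappa\alpha\beta\rho_e(\sigma_u-\sigma_v)+O(R^{-2}),$$
where
$$\kappa=\sum_{j\in\mathbb Z}(-1)^jK_{\rm rc}\big(1,j+\tfrac12\big)=60\sum_{j\ge0}(-1)^jg\big(j+\tfrac12\big),\qquad g(y)=\frac{y(1-y^2)}{(1+y^2)^{7/2}}.$$
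We have $g(1/2)>1/6$ and $-g(3/2)>0$. Also $|g(y)|\le y^{-4}$ for $y\ge1$. By convexity of $y^{-4}$, the terms with $j\ge2$ total at most $\int_2^\infty y^{-4}dy=1/24$ in absolute value. Hence $\kappa>60(1/6-1/24)>7$. ∎

**Lemma III.4 (Master decomposition).** Let $\mu$ be the maximum cut size of the graph. Put
$$A=\tfrac12\big(D(P)+E_0+\varepsilon^4H_0\big),\qquad\Delta=\kappa\varepsilon^4s^{-5}.$$
The minimum bisection value is within $\Delta/4$ of $A-\mu\Delta$.

*Proof.* The signs $\rho_e$ can be chosen independently. The minimum of $\rho_e(\sigma_u-\sigma_v)$ is $-2$ if $\sigma$ cuts $e$, and $0$ otherwise. Lemma III.3 thus gives
$$\min H=H_0-2\kappa s^{-5}\mu+O(s^{-6}).$$
By Lemma III.2, the minimum bisection value is $A-\mu\Delta+O(\Delta/s)$. For large $s$ the error is below $\Delta/4$. ∎

## 14. Decision threshold and unary bounds

*Proof of Theorem III.1.* For the question "is $\mu\ge c$?", take the threshold $B=A-(c-\frac12)\Delta$.

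**The "if" proof.** If $\mu\ge c$, Lemma III.4 gives a bisection of value at most $B-\Delta/4$.

**The "only if" proof.** If $\mu\le c-1$, every bisection has value at least $B+\Delta/4$.

**Polynomial bounds.** The number of points, their coordinates and $1/\Delta$ are bounded by fixed powers of $s$. The coordinates and $A$ are explicit sums of polynomially many rationals and square roots. The series for $\kappa$ has tail $O(J^{-3})$ after $J$ terms. All data can therefore be computed to any inverse-polynomial accuracy in polynomial time. This proves (a).

**Transfer to dispersion.** Set $k=|P|/2$ and $h_i=-\frac12\sum_j|p_i-p_j|$. Then
$$D(S)+\sum_{i\in S}h_i=-\tfrac12\operatorname{cut}(S),$$
which proves (b). Embed the plane isometrically as $\Pi$, apply Lemma II.2, and append zero coordinates when $d>3$. This proves (c). ∎

# Part IV: Global Synthesis

## 15. Combined landscape

| Norm | $d\le2$ | Fixed $d\ge3$ |
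|---|---|---|
| $\ell_1,\ \ell_\infty$ | Polynomial time | Strongly NP-complete |
| $\ell_2$ | Polynomial on a real RAM; polynomial in $\log(1/\varepsilon)$ on a Turing machine | Strongly NP-hard |

None of the hard cases has an FPTAS unless P = NP, although all have a PTAS [4].

The proof of Lemma I.4 works in every dimension. The step that is special to the plane is rounding: points in convex position have a cyclic order in which every halfplane is an interval. A third coordinate instead provides room for arbitrary scores on a planar instance.

## 16. Named open problems

**Open Problem A: a combinatorial planar algorithm.** The program (5.2) is polynomial but large. Can the optimum be found by flow methods, or in near-quadratic time?

**Open Problem B: all three-dimensional norms.** Is MSD NP-hard for every computable norm on $\mathbb R^3$? The remaining $\ell_p$ norms are the natural first case.

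**Open Problem C: exact Euclidean bit complexity.** Theorem I.1 does not place the exact Euclidean decision problem in P on a Turing machine. Already for $k=n$, that problem compares a sum of square roots with a rational number, for which no polynomial-time algorithm is known.
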